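\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Nonlinear Landau damping in space]{Nonlinear Landau damping in space and penetration of an oscillating field into a plasma half-space}
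\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve Landau's half-space problem for the nonlinear Vlasov--Poisson system, near compactly supported Gevrey equilibria that are flat at zero velocity. A small, nonresonant, time-periodic field at a reflecting wall produces a periodic solution whose field converges to Landau's bulk value at a stretched exponential rate in the distance from the wall. The proof treats this distance as an evolution variable, in norms for which reflection restores the regularity lost to plasma echoes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

This paper concerns the behavior as $x\to\infty$ of time-periodic solutions of the Vlasov--Poisson system
\begin{equation}\label{VP}
\pa_tf+v\pa_xf+E\pa_vf=0,\qquad \pa_xE=\int_\R f\,dv-\omega_p^2,
\end{equation}
for $t\in\T=\R/2\pi\Z$, $x\geq0$, $v\in\R$, with specular reflection and a prescribed field at the wall:
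\begin{equation}\label{wall}
f(t,0,v)=f(t,0,-v),\qquad E(t,0)=E^0(t).
\end{equation}
The driving frequency is normalized to $1$, and $\omega_p$ is the plasma frequency.

Landau's paper \cite{L} solves two linearized problems. The first is the initial value problem, in which the field decays in time. Its nonlinear version was settled on the torus by Mouhot and Villani \cite{MV}. The second is the linearization of \eqref{VP}--\eqref{wall}. Landau found that far from the wall the field tends to the applied field divided by the dielectric constant, the remainder being damped \emph{with distance}. Damping with distance from a source is also what Malmberg and Wharton measured \cite{MW}. As far as we know, it has not been proved for the nonlinear equations near any equilibrium. We prove it here for a class of equilibria that contains arbitrarily good approximations of any nonresonant Maxwellian.

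The result does not follow from the temporal theory by exchanging $t$ and $x$. The coefficient of $\pa_x$ changes sign, so that \eqref{VP} has no well-posed Cauchy problem in $x$. Incoming particles are prescribed at infinity. They cross the whole field, are reflected, and then help to create the field that they have crossed. Proofs of nonlinear damping give up some Gevrey regularity in order to control plasma echoes. Around a closed loop, all of this regularity has to be recovered.

\subsection{Assumptions}
Fix a Gevrey order $\gamma\in(1,3)$, and set $s=1/\gamma\in(\frac13,1)$. A function $\psi$ is called \emph{Gevrey} if $|\psi^{(j)}|\leq K^{j+1}j!^\gamma$ for some $K$ and all $j\geq0$.

\medskip
\noindent{\bf Hypothesis (H1)} The equilibrium $\mu(v)$ is even and Gevrey, and $\int\mu\,dv=\omega_p^2$. There are $0<v_0<v_1$ such that $\mu$ is constant on $[0,v_0]$, $\mu'<0$ on $(v_0,v_1)$, and $\mu=0$ on $[v_1,\infty)$.
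\medskip

The dielectric function at frequency $n\geq1$ and wave number $n\theta$ is
\begin{equation}\label{diel}
D_n(\theta)=1-\frac{\Omega(\theta)}{n^2},\qquad
\Omega(\theta)=\int_0^\infty\frac{-2v\mu'(v)}{1-\theta^2v^2-i0}\,dv .
\end{equation}
We have $\Omega(0)=\omega_p^2$, and we define $\omega_*>\omega_p$ by $\omega_*^2=\Omega(1/v_1)$.

\medskip
\noindent{\bf Hypothesis (H2)} The interval $[\omega_p,\omega_*]$ contains no integer.
\medskip

We shall see that (H2) holds exactly when no $D_n$ has a real zero. When it fails, the linearized system already has an undamped wave at some harmonic of the driving frequency.

\medskip
\noindent{\bf Hypothesis (H3)} The applied field $E^0=\sum_{n\neq0}E^0_ne^{int}$ is real, and $|E^0_n|\leq\eps e^{-\lambda_0|n|^s}$ for a fixed $\lambda_0>0$.

\subsection{Results}
Let $\xi$ be the periodic solution of
\begin{equation}\label{xi}
\xi''+\omega_p^2\xi=E^0,\qquad\text{so that}\qquad \xi''(t)=\sum_{n\neq0}\frac{E^0_ne^{int}}{1-\omega_p^2/n^2}.
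\end{equation}
Thus $\xi''$ is Landau's bulk field, and $\xi$ is the displacement of a homogeneous plasma in this field. We require the incoming particles to be in equilibrium in the oscillating frame:
\begin{equation}\label{inf}
\lim_{x\to\infty}\ \sup_{t\in\T,\ v\leq0}\big|f(t,x,v)-\kappa\mu(v-\xi'(t))\big|=0 .
\end{equation}
The constant $\kappa$ is one of the unknowns. It is needed because the field changes the mean density of the outgoing particles, while the plasma must remain neutral at infinity. Our main result is the following.

\begin{theorem}\label{main}
Assume Hypotheses (H1)--(H3). There are $\eps_0,c,C>0$, depending only on $\mu$, $\gamma$ and $\lambda_0$, such that for $\eps\leq\eps_0$ problem \eqref{VP}, \eqref{wall}, \eqref{inf} has a smooth time-periodic solution $(f,E,\kappa)$, with $f\geq0$ and $|\kappa-1|\leq C\eps^2$, which has the following properties.
\begin{enumerate}
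\item[(i)] The field is damped in space:
\[
|E(t,x)-\xi''(t)|\leq C\eps e^{-cx^s}\qquad(t\in\T,\ x\geq0).
\]
\item[(ii)] The particles scatter. There is a smooth $f_\infty(t,v)$, equal to $\kappa\mu(v)$ for $v\leq v_0/2$, such that
\[
\Big|f\big(t,x,v+\xi'(t)\big)-f_\infty\Big(t-\frac{x-\xi(t)}v,v\Big)\Big|\leq C\eps e^{-cx^s}\qquad(v\neq0).
\]
\item[(iii)] One has $f=\kappa\mu(0)$ for $|v|\leq v_0/2$. Among smooth solutions with this property, the solution is unique in the Gevrey ball $\cB_{\varrho_0}$ of \eqref{ball}, whose radius is independent of $\eps$.
\end{enumerate}
\end{theorem}

In particular, the bulk field has no nonlinear correction. Landau's solution of the linearized problem is $E^\lin=2\operatorname{Re}\sum_{n\geq1}E_n^\lin(x)e^{int}$, where
\begin{equation}\label{landau}
E_n^\lin(x)=\frac{2E^0_n}{\pi}\int_0^\infty\frac{\sin(n\theta x)}{\theta\,D_n(\theta)}\,d\theta,\qquad x>0 .
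\end{equation}
The construction justifies this formula on the whole half-line.

\begin{corollary}\label{cor}
The solution of Theorem~\ref{main} satisfies $|E(t,x)-E^\lin(t,x)|\leq C\eps^2e^{-cx^s}$.
\end{corollary}

\subsection{Applications to nearly Maxwellian plasmas}
Let $M$ be a centered Maxwellian whose plasma frequency $(\int M)^{1/2}$ is not an integer. Take a Gevrey function $\psi$ that vanishes on $(-\infty,0]$, has values in $(0,1]$ on $(0,\infty)$, and equals $1$ on $[1,\infty)$. For $R>1$ the equilibrium
\[
\mu_R(v)=-\int_{|v|}^\infty M'(u)\,\psi(Ru-1)\,\psi(R-u)\,du
\]
satisfies (H1) with $v_0=1/R$ and $v_1=R$, and $\mu_R\to M$ in $C^1(\R)$ as $R\to\infty$. For $0<v<R$ we have $\psi(R-v)/(1-v^2/R^2)\leq C(1+v)$. By dominated convergence, both $\omega_p^2$ and $\omega_*^2$ tend to $\int M$. Hence (H2) holds for large $R$, and our results apply to $\mu_R$, for example with Landau's datum $E^0=\eps\cos t$.

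Extending the solution by $f(t,-x,-v)=f(t,x,v)$ and $E(t,-x)=-E(t,x)$, one also obtains the response of an unbounded plasma to a transparent grid with surface charge $2E^0(t)$.

\subsection{Discussion and open problems}
Let $y$ denote distance from the wall and $w=1/v$. Free transport is then $L=\pa_y+w\pa_t$. The counterparts of the norms used in the temporal theory measure regularity along $\pa_t$ and $\pa_w+y\pa_t$. They do not distinguish incoming from outgoing particles. In units where $|w|<1$ on the support of the perturbation, we add the vector field
\[
V=y(\pa_t+\pa_y)+(1-w)\pa_w,\qquad [L,V]=L .
\]
Gevrey regularity along $V$ can be propagated with \emph{no loss of radius}, because $V$ generates a symmetry of free transport whose parameter may be carried along as a passive variable. At the wall $V=(1-w)\pa_w$, and $1-w$ is larger for incoming particles ($w<0$) than for outgoing ones. Reflection therefore increases the radius of regularity. Lemma~\ref{refl} shows that this gain pays for the losses on the way in and on the way out.

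\subsubsection{Relation to previous work}
Spatial echoes were predicted in \cite{GOM}. For the formal theory of spatial damping and echoes, including echoes caused by a reflecting boundary, see the surveys \cite{K,P}. Time-periodic solutions of Vlasov--Poisson boundary value problems were constructed by Bostan and Poupaud \cite{BP} and by Bostan \cite{B}. Those results are for bounded domains with prescribed inflow, and do not address damping.

The temporal theory on the torus \cite{MV} was extended to Gevrey orders below $3$ in \cite{BMM,GNR}, and to order $3$ in \cite{IPWW}. The final data problem, which is analogous to that for our incoming particles, is treated in \cite{CM,HV,IPWW,BCGIR}. See \cite{N,IN} for recent work on unbounded domains. All of these papers concern decay in time.

We take from \cite{MV,BMM,GNR} the use of a decreasing radius, the commutator estimate, and the analysis of resonances that leads to the threshold $s>1/3$. Our norm for the field is modeled on that of \cite{GNR}. Pogan and Zumbrun \cite{PZ} solved the steady Boltzmann equation as an ill-posed evolution in $x$, by a fixed point argument on the half-line in which the linear part is inverted as a Fourier multiplier on the line. We use a scheme of that kind, with phase mixing in place of the collisional spectral gap. Commuting vector fields were applied to Vlasov--Poisson by Smulevici \cite{S}, and flatness conditions near grazing velocities appear in Guo \cite{G}. The new ingredients here are the norms built on $V$ and the gain at reflection.

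\subsubsection{Open problems}
Our theorem does not cover the exact Maxwellian. We use flatness at $v=0$ to disregard particles that graze the wall or are turned back by the field. We use compact support because the gain at reflection vanishes as $w\to0$. Removing the second restriction, and recovering the rate $e^{-cx^{2/3}}$ that Landau found for Gaussian tails, seems to require weights that depend on $w$. We also do not know whether the periodic solution is stable for the initial value problem.

\medskip
{\bf A glossary of notation:} For a function $F$ of $t\in\T$, $F_n$ is its $n$th Fourier coefficient and $\overline F=F_0$ is its mean. We write $[n]=\max(1,|n|)$ and $\jp y=1+|y|$. For $\zeta=(n,\eta)\in\Z\times\R$ we set $|\zeta|=|n|+|\eta|$, $\jp\zeta=1+|\zeta|$ and $\int d\zeta=\frac1{2\pi}\sum_n\int d\eta$. If $h$ vanishes near $w=0$, then $h_\pm=h\,1_{\{\pm w>0\}}$. The letters $C,c$ denote positive constants that do not depend on $\eps$ or on the functions being estimated.

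\section{Reduction to an evolution equation in space}\label{s2}

In this section we remove the bulk oscillation and rewrite the problem in terms of inverse velocity. The scaling $(x,v,E,f)\mapsto(rx,rv,rE,f/r)$ preserves \eqref{VP}, $\omega_p$ and $\omega_*$, so we may assume $v_0=4$. Put $w_1=1/v_1$ and
\[
p(w)=-w^{-5}\mu'(1/w),\qquad p_k=w^kp,\qquad k_D^2=\int_\R p_4\,dw>0 .
\]
The function $p$ is even, Gevrey, and supported in $w_1\leq|w|\leq\frac14$, and $\int p_2\,dw=\omega_p^2$. Let $I=[w_1/2,1/3]$. Fix an even Gevrey function $\phi$, equal to $1$ near $\pm I$ and supported in $w_1/4\leq|w|\leq1/2$, and put $\phi_k=w^k\phi$. Fix also a Gevrey function $\chi$ with $\chi(0)=0$ and $\chi=1$ on $[1,\infty)$.

For small $\eps$ we introduce coordinates $y\geq0$, $u\in\R$, and a new field $U$, by
\begin{equation}\label{coord}
x=y+\chi(y)\xi(t),\qquad v=au+\chi\xi',\qquad a=1+\chi'\xi,\qquad E(t,x)=U(t,y)+\chi\xi''.
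\end{equation}
Then $dx\,dv=a^2dy\,du$. The particle trajectories satisfy $\dot y=u$ and $a\dot u=F^1u^2+F^2u+F^3$, where
\[
F^1=-\chi''\xi,\qquad F^2=-2\chi'\xi',\qquad F^3=U .
\]
We look for $f$ in the form
\begin{equation}\label{fg}
f=\kappa\mu(u)+a^{-2}w^3g(t,y,w),\qquad w=1/u,
\end{equation}
with $g$ supported in $\{|w|\in I\}$. In conservative form, the Vlasov equation reads
\[
\pa_t(w^3g)+\pa_y(uw^3g)+\pa_u(\dot u\,w^3g)=-\kappa a^2\dot u\,\mu'(u).
\]
Multiplying by $u^2$ and using $u^2\pa_u=-\pa_w$, we obtain
\begin{equation}\label{kin}
Lg=\pa_w(Bg)+S,\qquad L=\pa_y+w\pa_t,
\end{equation}
where
\begin{equation}\label{BS}
B=\sum_{k=1}^3B^k\phi_k,\qquad B^k=F^k/a,\qquad S=\kappa a\sum_{k=1}^3F^kp_k .
\end{equation}
Inserting the cutoff $\phi$ in $B$ has no effect on the support of $g$.

\begin{definition}
A function is \emph{rapidly decreasing} if it is smooth for $y>0$ and all its derivatives $(y\pa_y)^j\pa_t^k\pa_w^l$ are $O(\jp y^{-N})$ for every $N$. The \emph{profile} of $g$ is $G(t,y,w)=g(t+yw,y,w)$. We call $g$ \emph{regular} if it is smooth for $y>0$ and supported in $\{|w|\in I\}$, if $Lg$ is rapidly decreasing, and if all derivatives $\pa_t^k\pa_w^lG$ are bounded.
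\end{definition}

Since $\pa_yG$ is the profile of $Lg$, the profile of a regular function has smooth limits at $y=0$ and $y=\infty$. Specular reflection and \eqref{inf} become
\begin{equation}\label{BC}
g(t,0,w)=-g(t,0,-w),\qquad G(t,\infty,w)=0\quad\text{for }w<0 .
\end{equation}
We define $\cJ g$ by $(\cJ g)_0=0$ and $(\cJ g)_n=\frac1{in}\int g_n\,dw$ for $n\neq0$.

\begin{lemma}\label{red}
Let $U$ be rapidly decreasing, and let $g$ be a regular solution of \eqref{kin}--\eqref{BC}. Then $(f,E)$ satisfies the Poisson equation and $E(t,0)=E^0(t)$ if and only if
\begin{align}
U-\overline U&=(1-\chi)E^0-\cJ g,\label{A}\\
\overline U''&=\kappa\,\overline{a(k_D^2U-\omega_p^2F^1)}-\int\overline{Bg}\,dw,\qquad \overline U(0)=0,\label{Z}\\
\kappa&=1+\omega_p^{-2}\int_0^\infty\!\!\int\sgn(w)\,\overline{Bg}\,dw\,dy.\label{K}
\end{align}
In that case $f$ and $E$ are smooth up to the wall.
\end{lemma}

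\begin{proof}
Let $\rho=\int f\,dv$. By \eqref{fg} and conservation of mass,
\[
a\rho=\kappa\omega_p^2a^2+\int wg\,dw,\qquad \pa_t(a\rho)+\pa_y\int g\,dw=0 .
\]
By \eqref{xi} and \eqref{coord}, the Poisson equation and its boundary condition are
\begin{equation}\label{Poi}
\pa_y(U+\chi E^0)=a\rho-\omega_p^2,\qquad U(t,0)=E^0(t).
\end{equation}
For $n\neq0$ the first equation says that $(U+\chi E^0+\cJ g)_n$ is constant. Since $\cJ g=0$ at $y=0$, the nonzero modes of \eqref{Poi} are equivalent to \eqref{A}.

The mean of the first equation in \eqref{Poi} holds if and only if it holds after differentiation in $y$ and also in the limit $y\to\infty$. Differentiation gives \eqref{Z}, because
\[
\pa_y\overline g=\pa_w\overline{Bg}+\overline S,\qquad \int wS\,dw=\kappa a(\omega_p^2F^1+k_D^2U),\qquad \pa_y(a^2)=-2aF^1 .
\]
The limit gives $(\kappa-1)\omega_p^2+\int w\overline g(\infty,w)\,dw=0$. By \eqref{BC},
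\[
\int w\overline g(\infty,w)\,dw=\Big[\int|w|\overline g\,dw\Big]_{y=0}^{y=\infty}
=\int_0^\infty\!\!\int\big(-\sgn(w)\overline{Bg}+|w|\overline S\big)\,dw\,dy .
\]
The part of $S$ that is even in $w$ is $\kappa aF^2p_2=-\kappa\pa_t(a^2)p_2$, which has mean zero. So the limit condition is \eqref{K}. Finally, \eqref{kin} and \eqref{Poi} express $\pa_yg$ and $\pa_yU$ in terms of derivatives in $t$ and $w$. Smoothness up to $y=0$ follows by induction.
\end{proof}

\section{Gevrey norms and invertibility of the linearization}\label{s3}

In this section we define the space of fields and invert the linear part of \eqref{A}--\eqref{Z} on it.

For a function $h(t,y,w)$, let $h^\sharp$ be the formal Taylor series at $\sigma=0$ of
\begin{equation}\label{sharp}
h\big(t+\tau y,\ (1+\tau)y,\ w+\sigma(1-w)\big),\qquad \tau=\frac\sigma{1-\sigma}.
\end{equation}
These changes of variables form the flow of $V$, reparametrized. Clearly $(hh')^\sharp=h^\sharp h'^\sharp$, and $\sharp$ commutes with $\pa_t$. By the chain rule,
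\begin{equation}\label{rules}
Lh^\sharp=\frac{(Lh)^\sharp}{1-\sigma},\qquad (\pa_wh)^\sharp=\frac{\pa_wh^\sharp}{1-\sigma},\qquad
\Big(\int h\,dw\Big)^\sharp=(1-\sigma)\int h^\sharp\,dw .
\end{equation}
For a formal series $X=\sum_{j\geq0}X_{[j]}\sigma^j$ and $m\geq0$, put
\[
|X|_m^2=\sum_{j\geq0}A_j(m)^2|X_{[j]}|^2,\qquad A_j(m)=\frac{(1+j)\lambda^je^{3m}}{(1+j+m)^{(\gamma-1)j}} .
\]
The parameter $\lambda>0$ will be subject to finitely many smallness conditions, which involve only $\mu,\gamma,\lambda_0,\chi,\phi$. We regard it as fixed, and constants may depend on it unless we say otherwise.

\begin{lemma}\label{series}
The following hold for $m,m'\geq0$.
\begin{enumerate}
\item[(i)] $1\leq\frac d{dm}\log A_j(m)\leq3$. In particular $|X|_m\leq e^{-m'}|X|_{m+m'}$.
\item[(ii)] $|XY|_{m+m'}\leq3|X|_m|Y|_{m'}$.
\item[(iii)] If $X_{[0]}=0$, then $|XY|_{m+m'}\leq3\big(\frac{2+m}{1+m'}\big)^{\gamma-1}|X|_m|Y|_{m'}$.
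\item[(iv)] Let $X=\sum x_j\sigma^j$ or $X=\sum x_j\tau^j$, with $|x_j|\leq MK^jj!^{\gamma-1}$. If $\lambda\leq1/(2K+2)$, then $|X|_m\leq4Me^{3m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The derivative in (i) is $3-(\gamma-1)j/(1+j+m)$, and $0<\gamma-1<2$. Next,
\[
\frac{A_{i+j}(m+m')}{A_i(m)A_j(m')}\leq\Big(\frac1{1+i}+\frac1{1+j}\Big)\Big(1+\frac{m'}{1+i+m}\Big)^{-(\gamma-1)i}.
\]
The last factor is at most $1$, so (ii) follows from the Young and Cauchy--Schwarz inequalities. For $i\geq1$, Bernoulli's inequality gives
$(1+\frac{m'}{1+i+m})^i\geq1+\frac{m'}{2+m}\geq\frac{1+m'}{2+m}$, which proves (iii). For $1\leq i\leq j$, the coefficient of $\sigma^j$ in $\tau^i$ is $\binom{j-1}{i-1}$. Thus in both cases of (iv) we have $|X_{[j]}|\leq M(1+K)^jj!^{\gamma-1}$. Since $j!\leq(1+j)^j$, we get $|X|_m\leq Me^{3m}\sum(1+j)2^{-j}$.
\end{proof}

By (ii) and (iv), multiplication by $(1-\sigma)^{\pm1}$ is bounded for $|\cdot|_m$, uniformly in $m$. We use this without further comment. Now set
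\begin{equation}\label{param}
\beta=1+\frac{w_1}8,\qquad \delta=\frac{\log\beta}{1260},\qquad \nu=\frac{3s-1}2\in(0,1),\qquad d(y)=\delta\jp y^{-\nu},
\end{equation}
and
\[
m(y,n)=\big(\lambda[n](1+d(y))\jp y\big)^s .
\]
The derivative of $(1+d(y))\jp y$ lies in $[0,2]$, so
\begin{equation}\label{mlip}
m(y,n)\leq m(z,n)+\big(2\lambda[n]|y-z|\big)^s .
\end{equation}
For $q\in\{4,5\}$, let $\X_q$ be the Banach space of real smooth functions $F$ on $\T\times(0,\infty)$ such that
\[
\|F\|_q=\sup_{n\in\Z,\ y>0}\ [n]^{q+2/3}\jp y^{q+4}\,|F_n^\sharp(y)|_{m(y,n)}<\infty .
\]
Here $F^\sharp_n(y)$, the $n$th Fourier coefficient of $F^\sharp$, is the Taylor series of $e^{in\tau y}F_n((1+\tau)y)$. By Lemma~\ref{series}(i), each of its coefficients is $O(e^{-m(y,n)})$. By induction on the order of $y\pa_y$, elements of $\X_q$ are rapidly decreasing. The coefficient of order zero gives
\begin{equation}\label{decay}
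|F(t,y)|\leq C\|F\|_qe^{-cy^s}.
\end{equation}

\begin{lemma}\label{alg}
We have $\|FF'\|_q\leq C\|F\|_q\|F'\|_q$. For small $\eps$, the functions $(1-\chi)E^0$, $F^1$, $F^2$, $a-1$ and $a^{-1}-1$ have norm at most $C\eps$ in $\X_5$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{series}(ii), since $m(y,n)\leq m(y,l)+m(y,n-l)$ and $\sum_l([l][n-l])^{-r}\leq C[n]^{-r}$ for $r>1$.

Each of the first four functions has the form $\psi(y)b(t)$, where $\psi$ is Gevrey and vanishes for $y\geq1$, and $|n|^i|b_n|\leq\eps K^{i+1}i!^\gamma e^{-c|n|^s}$ for all $i$. For $y\leq1$, the coefficient of $\tau^j$ in $b_ne^{in\tau y}\psi(y+\tau y)$ is therefore at most $\eps K_1^{j+1}j!^{\gamma-1}e^{-c|n|^s}$, with $K_1$ and $c$ independent of $\lambda$. Since $m(y,n)\leq(4\lambda[n])^s$ there, Lemma~\ref{series}(iv) gives the bound when $\lambda$ is small. For $a^{-1}-1$ use the geometric series.
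\end{proof}

We call a family of functions $k_n(r)$, $r>0$, $n\in\Z$, \emph{admissible} if $k_{-n}$ is the complex conjugate of $k_n$ and, for some $K$,
\begin{equation}\label{adm}
r^i|k_n^{(j)}(r)|\leq K^{1+i+j}i!^\gamma\qquad\text{for all }i,j,n,r .
\end{equation}

\begin{lemma}\label{ker}
Let $(k_n)$ be admissible, and let $\lambda$ be small in terms of $K$. Define
\[
(TF)_n(y)=[n]\int k_n\big([n]\,|y\pm z|\big)F_n(z)\,dz,
\]
with either sign, the integral being over $(0,y)$ or over $(y,\infty)$. Then $T$ is bounded on $\X_q$.
\end{lemma}

\begin{proof}
Both domains of integration are invariant under simultaneous dilation of $y$ and $z$. With $r=[n]|y\pm z|$, it follows that
\[
(TF)_n^\sharp(y)=[n]\int(1+\tau)\,X\,F_n^\sharp(z)\,dz,\qquad X=k_n(r+\tau r)e^{in\tau(y-z)} .
\]
Apply \eqref{adm} with $i+l$ in place of $i$, use $(i+l)!\leq2^{i+l}i!\,l!$, and minimize over $l$. This gives \eqref{adm} with a larger $K$ and an extra factor $e^{-cr^s}$. Since $|n(y-z)|\leq r$, the coefficient of $\tau^j$ in $X$ is at most
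\[
\sum_{i\leq j}\frac{r^j|k_n^{(i)}(r)|}{i!\,(j-i)!}\leq K_1^{j+1}j!^{\gamma-1}e^{-cr^s},
\]
where $K_1$ and $c$ depend only on $K$ and $\gamma$. For small $\lambda$, Lemma~\ref{series}(iv) gives $|X|_{(2\lambda r)^s}\leq Ce^{-cr^s/2}$. We conclude by \eqref{mlip}, Lemma~\ref{series}(ii), the inequality $\jp y\leq\jp z\jp r$, and $[n]\,|dz|=|dr|$.
\end{proof}

Let $S$ be rapidly decreasing and supported in $\{|w|\in I\}$. The equation $Lg=S$ has a unique regular solution $g=L^{-1}S$ satisfying \eqref{BC}, namely
\[
g_n(y,w)=\begin{cases}
-\int_y^\infty e^{inw(z-y)}S_n(z,w)\,dz,&w<0,\\[3pt]
\int_0^ye^{-inw(y-z)}S_n(z,w)\,dz+\int_0^\infty e^{-inw(y+z)}S_n(z,-w)\,dz,&w>0.
\end{cases}
\]
Define $\cK_kF=\cJ L^{-1}(p_kF)$ and $\cD=\mathrm{Id}+\cK_3$. Let $\cG$ be the inverse of $\pa_y^2-k_D^2$ on bounded functions of $y>0$, with Dirichlet condition at $0$.

\begin{proposition}\label{linear}
Assume Hypotheses (H1) and (H2). The operators $\cK_1,\cK_2,\cK_3$ and $F\mapsto\cG\overline F$ are bounded on $\X_q$, and $\cD$ has a bounded inverse on $\X_q$.
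\end{proposition}

\begin{proof}
The kernel of $\cG$ is $(e^{-k_D(y+z)}-e^{-k_D|y-z|})/2k_D$, so Lemma~\ref{ker} applies to it. Let $\Pi_k(r)=\int_0^\infty e^{-irw}p_k(w)\,dw$. For $n\neq0$,
\begin{equation}\label{Kk}
\begin{split}
in(\cK_kF)_n(y)={}&\int_0^y\Pi_k(n(y-z))F_n(z)\,dz-(-1)^k\int_y^\infty\Pi_k(n(z-y))F_n(z)\,dz\\
&+(-1)^k\int_0^\infty\Pi_k(n(y+z))F_n(z)\,dz .
\end{split}
\end{equation}
Integration by parts in $w$ shows that $\Pi_k$ satisfies \eqref{adm}. Hence $\cK_k$ is bounded.

Let $n\geq1$. By \eqref{Kk}, $\cK_3$ acts on the odd extension of $F_n$ as convolution with $\frac1{in}\Pi_3(n|\cdot|)$. Substituting $v=1/w$ in \eqref{diel}, we find
\begin{equation}\label{Om}
\Omega(\theta)=\int_0^\infty p_3(w)\Big(\frac1{w+\theta-i0}+\frac1{w-\theta-i0}\Big)dw=i\int_\R e^{-i\theta r}\Pi_3(|r|)\,dr .
\end{equation}
So $\cD$ is the Fourier multiplier with symbol $D_n(\theta)$ at wave number $n\theta$. By \eqref{Om}, $\Omega$ is even and Gevrey on $\R$. It extends holomorphically to the complex region $|\theta|>1/4$, and is $O(\theta^{-2})$ at infinity.

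On $[0,w_1]$ the function $\Omega$ increases from $\omega_p^2$ to $\omega_*^2$. On $(w_1,1/4)$ its imaginary part is $\pi p_3(\theta)>0$. On $[1/4,\infty)$ it is negative. Thus (H2) says exactly that the compact set $\Omega(\R)\cup\{0\}$ contains no $n^2$ with $n\geq1$. The maps $z\mapsto z/(n^2-z)$ are then holomorphic and uniformly bounded on a fixed neighborhood of this set. Consequently the functions
\[
R_n=\frac1{D_n}-1=\frac\Omega{n^2-\Omega}
\]
are Gevrey on $\R$, uniformly in $n$. For some $\theta_0$, they are also holomorphic and uniformly $O(\theta^{-2})$ in $|\theta|>\theta_0-1$. Put
\begin{equation}\label{kn}
k_n(r)=\frac1{2\pi}\int_\R e^{i\theta r}R_n(\theta)\,d\theta,\qquad r>0 .
\end{equation}
By Cauchy's theorem we may replace $\R$ by the boundary of the half-disc $\{|\theta|\leq\theta_0,\ \operatorname{Im}\theta\geq0\}$. On this closed contour $|e^{i\theta r}|\leq1$, and $R_n$ is holomorphic near the arc, including its endpoints. Integration by parts gives
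\[
r^l|k_n^{(j)}(r)|\leq\oint|\pa_\theta^l(\theta^jR_n)|\,|d\theta|\leq K^{1+l+j}l!^\gamma .
\]
Set $k_0=0$ and define $k_{-n}$ by conjugation. Then $(k_n)$ is admissible. Comparing symbols, we see that
\begin{equation}\label{Dinv}
(\cD^{-1}F)_n(y)=F_n(y)+|n|\int_0^\infty\big[k_n(|n||y-z|)-k_n(|n|(y+z))\big]F_n(z)\,dz
\end{equation}
defines a two-sided inverse of $\cD$ on each bounded mode. It is bounded on $\X_q$ by Lemma~\ref{ker}.
\end{proof}

\section{Solutions of the Vlasov equation in a given field}\label{s4}

In this section we estimate solutions of \eqref{kin}, \eqref{BC} when $B$ and $S$ are given. For a function $h(t,y,w)$ we define the series-valued transform
\[
\widehat h(y,\zeta)=\frac1{2\pi}\iint h^\sharp(t+yw,y,w)e^{-int-i\eta w}\,dt\,dw,\qquad\zeta=(n,\eta).
\]
It takes products to convolutions in $\zeta$. By \eqref{rules},
\begin{equation}\label{hat}
\pa_y\widehat h=\frac{\widehat{Lh}}{1-\sigma},\qquad
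\widehat{\pa_wh}=\frac{i(\eta-ny)}{1-\sigma}\,\widehat h,\qquad
\Big(\int h\,dw\Big)^\sharp_n=(1-\sigma)\,\widehat h(y,n,ny).
\end{equation}
If $g$ is regular, the profile of $g^\sharp$ is the Taylor series of $G(t,(1+\tau)y,w+\sigma(1-w))$. Each of its coefficients is bounded in every Sobolev space in $(t,w)$. As $y\to0$ or $y\to\infty$, the $j$th coefficient tends to the corresponding limit of $(1-w)^j\pa_w^jG/j!$.

We use different weights for outgoing and incoming particles. With $d=d(y)$ as in \eqref{param}, let
\[
N^+(y,\zeta)=(1+d)(|n|+|\eta|),\qquad N^-(y,\zeta)=\big(1+(1+2y)d\big)|n|+(1-d)|\eta|,
\]
and $m^\pm=(\lambda N^\pm)^s$. Each $m^\pm$ is subadditive in $\zeta$, and
\[
\tfrac12|\zeta|\leq N^\pm(y,\zeta)\leq2\jp y|n|+2|\eta| .
\]
The weights are chosen so that
\begin{equation}\label{weights}
m^\pm(y,n,ny)=m(y,n)\quad(n\neq0),\qquad \mp\pa_ym^\pm\geq c\jp y^{-1-\nu}m^\pm .
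\end{equation}
To check the second property for $m^-$, note that $((1+2y)d)'\geq2(1-\nu)d$. Thus both weights agree with that of the field at $\eta=ny$, and both decrease in the direction of motion. For $h$ vanishing near $w=0$, put
\[
\|h\|_{y,q}^2=\sum_\pm\int\jp\zeta^{2q}\,|\widehat{h_\pm}(y,\zeta)|^2_{m^\pm(y,\zeta)}\,d\zeta,\qquad \tn h_q=\sup_{y\geq0}\|h\|_{y,q}.
\]

\begin{lemma}\label{prod}
Let $3\leq q\leq5$, and let $\psi$ be one of $\phi,\phi_k,\phi_k',p_k$. Uniformly in $y$,
\begin{enumerate}
\item[(i)] $\|hh'\|_{y,q}\leq C\|h\|_{y,q}\|h'\|_{y,q}$ and $\|\pa_wh\|_{y,q}\leq C\jp y\|h\|_{y,q+1}$;
\item[(ii)] $\|F\psi\|_{y,q}\leq C\jp y^{-4}\|F\|_q$ for $F\in\X_q$, $q\in\{4,5\}$;
\item[(iii)] $\jp\zeta^q|\widehat{\psi h_\pm}(y,\zeta)|_{m^\pm(y,\zeta)}\leq C\|h\|_{y,q}$ for all $\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The product estimate follows from Lemma~\ref{series}(ii), subadditivity of $m^\pm$, and Young's inequality, since $\jp\zeta^{-q}\in L^2$. The second estimate in (i) follows from \eqref{hat}.

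Let $\Psi(\eta)=\int\psi_\pm^\sharp e^{-i\eta w}dw$. Its $j$th coefficient is the Fourier transform of $(1-w)^j\psi_\pm^{(j)}/j!$. Integration by parts bounds it by $K^{j+1}j!^{\gamma-1}e^{-c|\eta|^s}$, with $K,c$ independent of $\lambda$. For small $\lambda$ we deduce $|\Psi(\eta)|_{(2\lambda|\eta|)^s}\leq Ce^{-c|\eta|^s/2}$. Now
\[
\widehat{F\psi_\pm}(y,\zeta)=F_n^\sharp(y)\Psi(\eta-ny),\qquad m^\pm(y,\zeta)\leq m(y,n)+(2\lambda|\eta-ny|)^s,
\]
and $\jp\zeta\leq2[n]\jp y\jp{\eta-ny}$. This gives (ii), because $\sum[n]^{-4/3}<\infty$. Finally, $2\pi\widehat{\psi h_\pm}$ is the convolution in $\eta$ of $\Psi$ and $\widehat{h_\pm}$, so (iii) follows from the Cauchy--Schwarz inequality.
\end{proof}

At $y=0$ the series $h^\sharp$ depends only on the trace of $h$. For a function $h(t,w)$ on the wall, supported in $\{-w\in I\}$, let $\|h\|_{*,q}$ be defined like $\|h\|_{0,q}$, but with $m^-(0,\zeta)$ replaced by the smaller weight
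\[
m^*(\zeta)=(\lambda N^*(\zeta))^s,\qquad N^*(\zeta)=(1+\delta)|n|+(1-2\delta)|\eta| .
\]
The next lemma is the key step. It says that reflection takes the smallest of our weights at the wall to the largest.

\begin{lemma}\label{refl}
Let $h(t,w)$ be smooth and supported in $\{-w\in I\}$, and let $\widetilde h(t,w)=h(t,-w)$. Then $\|\widetilde h\|_{0,q}\leq C\|h\|_{*,q}$ for $3\leq q\leq5$.
\end{lemma}

\begin{proof}
The $j$th coefficient of $h^\sharp$ is $(1-w)^j\pa_w^jh/j!$, and likewise for $\widetilde h$. Within complex distance $w_1/8$ of the support of $\phi_+$ we have $|1-w|\leq1$. Within the same distance of the support of $\phi_-$ we have $|1-w|\geq\beta$. By Cauchy's estimates, the functions
\[
\phi_+(w)(1-w)^j\qquad\text{and}\qquad\phi_-(w)\beta^j(1-w)^{-j}
\]
are Gevrey uniformly in $j$. Their Fourier transforms are thus bounded by $Ce^{-c|\eta|^s}$, with $C,c$ independent of $j$ and $\lambda$. By Lemma~\ref{series}(i), a shift of $\eta$ by $\eta'$ changes $A_j(m^*(\zeta))$ and $A_j(m^+(0,\zeta))$ by a factor at most $e^{3(2\lambda|\eta'|)^s}$. For small $\lambda$, multiplication by these functions is therefore bounded, uniformly in $j$, on the Sobolev spaces with these Fourier weights. Write $H$ for the ordinary Fourier transform of $h$. Summing over $j$, we obtain
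\[
\|\widetilde h\|_{0,q}^2\leq C\int\jp\zeta^{2q}|e^{i\eta\sigma}|^2_{m^+(0,\zeta)}|H|^2d\zeta,\qquad
\int\jp\zeta^{2q}|e^{i\beta\eta\sigma}|^2_{m^*(\zeta)}|H|^2d\zeta\leq C\|h\|_{*,q}^2 .
\]
With $m=m^*(\zeta)$ and $m^+=m^+(0,\zeta)$, it remains to show that
\begin{equation}\label{gain}
|e^{i\eta\sigma}|_{m^+}\leq C|e^{i\beta\eta\sigma}|_m .
\end{equation}
If $m\leq1$, then $m^+\leq2$, and \eqref{gain} follows from Lemma~\ref{series}(i). Let $m>1$, and put $Z=\lambda|\eta|m^{1-\gamma}$. Since $\lambda N^*=m^\gamma$, we have $Z\leq2m$, and $m^+-m\leq3\delta Z$ by concavity. Let $T_j=A_j(m)|\eta|^j/j!$. For $1\leq j\leq m$,
\[
T_j\geq\frac{\lambda|\eta|}{j(1+j+m)^{\gamma-1}}\Big(\frac{j+m}{1+j+m}\Big)^{(\gamma-1)(j-1)}T_{j-1}\geq\frac Z{9e^2j}\,T_{j-1}.
\]
Hence $T_j\geq2T_{j-1}$ for $1\leq j\leq J:=\lfloor Z/140\rfloor$. Therefore
\[
|e^{i\eta\sigma}|_m^2=\sum_jT_j^2\leq\frac43\sum_{j\geq J}T_j^2\leq\frac43\beta^{-2J}|e^{i\beta\eta\sigma}|_m^2 .
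\]
By Lemma~\ref{series}(i), the ratio of the two norms in \eqref{gain} is at most $Ce^{9\delta Z}\beta^{-Z/140}$. This equals $C$, by the choice of $\delta$ in \eqref{param}.
\end{proof}

For $B=\sum_kB^k\phi_k$ with $B^k\in\X_q$, we write $\|B\|_q=\sum_k\|B^k\|_q$.

\begin{proposition}\label{transport}
There is $\varrho_1>0$ with the following property. Let $q\in\{4,5\}$ and $\|B\|_q\leq\varrho_1$, and let $S$ be rapidly decreasing. Then every regular solution of \eqref{kin}, \eqref{BC} satisfies
\[
\tn g_q\leq C\int_0^\infty\|S\|_{y,q}\,dy .
\]
\end{proposition}

\begin{proof}
Each of $g_\pm$ solves \eqref{kin} with $B_\pm$ and $S_\pm$. We fix the sign and omit it from the notation. Put $b=(1-\sigma)^{-2}\widehat B$. By \eqref{hat},
\begin{equation}\label{ghat}
\pa_y\widehat g(\zeta)=\int i(\eta''-n''y)\,b(\zeta')\,\widehat g(\zeta'')\,d\zeta'+\frac{(g\pa_wB+S)^\wedge(\zeta)}{1-\sigma},\qquad\zeta''=\zeta-\zeta' .
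\end{equation}
Let $\Lambda(\zeta)$ multiply the $j$th coefficient of a series by $\jp\zeta^qA_j(m^\pm(y,\zeta))$, so that $\|g\|_{y,q}$ is the norm of $\Lambda\widehat g$ in $L^2(d\zeta;\ell^2)$. We first compute $\pm\frac d{dy}\|g\|_{y,q}^2$ formally.

By \eqref{weights} and Lemma~\ref{series}(i), the derivative of $\Lambda$ contributes at most
\[
-c\jp y^{-2}\|g\|_{y,q+s/2}^2+C\jp y^{-2}\|g\|_{y,q}^2 .
\]
By Lemma~\ref{prod}, the last term of \eqref{ghat} contributes at most $C\jp y^{-4}\|g\|^2_{y,q}+C\|S\|_{y,q}\|g\|_{y,q}$. In the integral term we write
\[
\Lambda(\zeta)\big[b(\zeta')\widehat g(\zeta'')\big]=b_{[0]}(\zeta')\Lambda(\zeta'')\widehat g(\zeta'')+\cC .
\]
The first summand corresponds to applying $B\pa_w$ to each coefficient separately. Since $B$ is real, integration by parts bounds its contribution by $\sup_{t,w}|\pa_wB|\,\|g\|_{y,q}^2\leq C\jp y^{-4}\|g\|_{y,q}^2$.

To estimate $\cC$, let $m,m',m''$ be the values of $m^\pm(y,\cdot)$ at $\zeta,\zeta',\zeta''$, and let $W=|b(\zeta')|_{m'}|\widehat g(\zeta'')|_{m''}$. If $|\zeta''|\leq2\jp{\zeta'}$, Lemma~\ref{series}(ii) gives $|\cC|_{\ell^2}\leq C\jp{\zeta'}^qW$. If $|\zeta''|>2\jp{\zeta'}$, we claim that
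\begin{equation}\label{comm}
|\cC|_{\ell^2}\leq C\jp y\jp{\zeta'}\jp{\zeta''}^{q+s-1}W .
\end{equation}
Indeed,
\[
\cC=\Lambda(\zeta)\big[(b-b_{[0]})(\zeta')\,\widehat g(\zeta'')\big]+b_{[0]}(\zeta')\big(\Lambda(\zeta)-\Lambda(\zeta'')\big)\widehat g(\zeta'').
\]
The first term satisfies \eqref{comm} by Lemma~\ref{series}(iii), because $s(\gamma-1)=1-s$. For the second we have $e^{3m'}|b_{[0]}|\leq|b|_{m'}$ and $|\jp\zeta^q-\jp{\zeta''}^q|\leq C|\zeta'|\jp{\zeta''}^{q-1}$. Moreover $|m-m''|\leq m'$, so by Lemma~\ref{series}(i),
\[
\Big|\frac{A_j(m)}{A_j(m'')}-1\Big|\leq3|m-m''|e^{3m'}\leq C\jp y|\zeta'|\jp{\zeta''}^{s-1}e^{3m'} .
\]
This proves \eqref{comm}. Now $|\eta''-n''y|\leq\jp y|\zeta''|$ and $\jp\zeta^{1-q}\in L^2$, and in the second case $\jp\zeta$ and $\jp{\zeta''}$ are comparable. By Young's inequality and Lemma~\ref{prod}(ii), the contribution of $\cC$ is at most
\[
C\jp y^2\|B\|_{y,q}\|g\|_{y,q+s/2}^2\leq C\varrho_1\jp y^{-2}\|g\|_{y,q+s/2}^2 .
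\]
For small $\varrho_1$ it is absorbed by the negative term above. Gronwall's inequality gives
\begin{equation}\label{gpm}
\|g_-\|_{y,q}\leq C\int_y^\infty\|S\|_{z,q}\,dz,\qquad
\|g_+\|_{y,q}\leq C\|g_+\|_{0,q}+C\int_0^y\|S\|_{z,q}\,dz .
\end{equation}

To justify \eqref{gpm} when the right sides are finite, project \eqref{ghat} onto frequencies $|\zeta|\leq M$ and coefficients $j\leq M$. In the incoming case, prescribe the value zero at $y=M$ and extend by zero to $y>M$. The projection commutes with $\Lambda$, so the computation applies to the resulting linear ordinary differential equation, uniformly in $M$. A weak limit as $M\to\infty$ satisfies \eqref{gpm} and solves \eqref{ghat} with the same data as $\widehat g$. The system \eqref{ghat} is triangular in $j$, with the transport operator of \eqref{kin} on the diagonal. By the $L^2$ energy estimate for this operator and induction on $j$, the limit equals $\widehat g$.

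Finally, \eqref{BC} and Lemma~\ref{refl} give $\|g_+\|_{0,q}\leq C\|g_-\|_{0,q}$. Together with \eqref{gpm}, this proves the proposition.
\end{proof}

\section{Echo estimates and construction of damped solutions}\label{s5}

In this section we estimate the nonlinear part of the current,
\[
\cN(B,g)=\cJ L^{-1}\pa_w(Bg),
\]
and then solve \eqref{A}--\eqref{K} by contraction.

\begin{lemma}\label{echo}
Let $q\in\{4,5\}$ and $B=\sum_kB^k\phi_k$ with $B^k\in\X_q$. For regular $g$,
\[
\|\cN(B,g)\|_q+\Big\|\int\overline{Bg}\,dw\Big\|_q+\int_0^\infty\!\!\int|\overline{Bg}|\,dw\,dy\leq C\|B\|_q\tn g_q .
\]
\end{lemma}

\begin{proof}
We may assume $\|B\|_q=\tn g_q=1$. The third term is bounded by \eqref{decay}, since $|g|\leq C$. We have
\begin{equation}\label{conv}
\widehat{Bg_\pm}(z,n,\eta)=\sum_{k=1}^3\sum_{l\in\Z}(B^k)_l^\sharp(z)\,\widehat{\phi_kg_\pm}(z,n-l,\eta-lz).
\end{equation}
Take $n=\eta=0$. Since $m(z,0)\leq m(z,l)$, the bound for the second term follows from \eqref{hat}, Lemma~\ref{series}(ii) and Lemma~\ref{prod}(iii).

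Let $h=L^{-1}\pa_w(Bg)$. By \eqref{hat},
\begin{equation}\label{hhat}
\pa_z\widehat{h_\pm}(z,\zeta)=(1-\sigma)^{-2}\,i(\eta-nz)\,\widehat{Bg_\pm}(z,\zeta).
\end{equation}
Integrating from $0$ for $h_+$ and from $\infty$ for $h_-$, we obtain for $n\neq0$
\begin{equation}\label{duh}
\cN_n^\sharp(y)=\frac{1-\sigma}{in}\,\widehat{h_+}(0,n,ny)+\frac1{1-\sigma}\sum_\pm\int_{z>0,\ \pm(y-z)>0}|y-z|\,\widehat{Bg_\pm}(z,n,ny)\,dz .
\end{equation}

\smallskip
\noindent\emph{The integral terms.} For $\pm(y-z)>0$, put
\[
\vartheta=\frac{|y-z|}{\jp y},\qquad \eta'=ny-lz,\qquad P=|n|\jp y,\qquad Q=[l]\jp z,\qquad R=1+|n-l|+|\eta'|,
\]
and $\Delta=m^\pm(z,n,ny)-m(y,n)$. Integrating \eqref{weights} between $y$ and $z$, and using $s-\nu=(1-s)/2$, we find
\begin{equation}\label{Delta}
\Delta\geq c\,|n|^s\jp y^{(1-s)/2}\min(1,\vartheta).
\end{equation}
Also $m(y,n)+\Delta\leq m(z,l)+m^\pm(z,n-l,\eta')$ by subadditivity. In view of \eqref{conv}, Lemma~\ref{series}(i),(ii) and Lemma~\ref{prod}(iii), it suffices to bound $\sum_l\int\Gamma\,dz$ uniformly in $n\neq0$ and $y$, where
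\[
\Gamma=|y-z|\,\frac{\jp y^4|n|^{2/3}P^q}{\jp z^4[l]^{2/3}Q^qR^q}\,e^{-\Delta}.
\]
We distinguish three regions. In the last two, $\frac12\jp y<\jp z<\frac32\jp y$.

(a) $\vartheta\geq\frac12$. Here $\Delta\geq cP^{(1-s)/2}$ and $|y-z|\leq\jp y\jp z$. So $\Gamma\leq CQ^{-q}$, which is summable in $l$ and integrable in $z$.

(b) $\vartheta<\frac12$ and $R>P/2$. Here $\Gamma\leq C|y-z||n|^{2/3}[l]^{-q}\jp y^{-q}e^{-c|n|^s\vartheta}$. The contribution is at most $C\jp y^{2-q}|n|^{2/3-2s}$, which is bounded because $s>1/3$.

(c) $\vartheta<\frac12$ and $R\leq P/2$. Since $P\leq|l|\jp z+R$, we have $Q\geq P/2$ and $|l|\geq|n|/3$. Thus $\Gamma\leq C|y-z|e^{-\Delta}R^{-q}$. We claim that
\begin{equation}\label{res}
|y-z|e^{-\Delta}\leq C|n|R .
\end{equation}
Note that $\eta'=n(y-z)+(n-l)z$. If $l=n$, then $|y-z|\leq R$. If $R\geq\jp z/2$, then $|y-z|\leq2R$. In the remaining case $|n||y-z|\geq z-|\eta'|\geq\jp z/2$, so that $|n|\vartheta\geq1/4$. Then \eqref{Delta} gives
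\[
\Delta\geq c\,|n|\vartheta\Big(\frac{\jp y}{n^2}\Big)^{(1-s)/2}\geq c'\Big(\frac{|y-z|}{|n|}\Big)^{(1-s)/2},
\]
and \eqref{res} follows. Since $|n|\,|dz|\leq3|d\eta'|$, region (c) contributes at most $C\sum_l\int R^{1-q}d\eta'$. This is bounded because $q>3$.

\smallskip
\noindent\emph{The reflected term.} Let $z_*=\min(z,1)$ and $\Delta_*=m^-(z,\zeta)-m^*(\zeta)$. We have
\[
N^-(z,\zeta)\geq N^-(z_*,\zeta)\geq N^*(\zeta)+\delta|\eta|+cz_*|\zeta|,
\]
and hence $\Delta_*\geq c\jp\zeta^{s-1}(|\eta|+z_*|\zeta|)$. Since $|\eta-nz|\leq\jp z(|\eta|+z_*|\zeta|)$ and $\frac23-s<\frac13$, it follows that
\[
\jp\zeta^{-1/3}|\eta-nz|e^{-\Delta_*}\leq C\jp z\jp\zeta^{2/3-s}e^{-cz_*\jp\zeta^s}\leq C\jp z\,z_*^{-\gamma/3}.
\]
By Lemma~\ref{prod}, $\|Bg\|_{z,q}\leq C\jp z^{-4}$. Integrate \eqref{hhat} for $h_-$ over $(0,\infty)$, and apply Lemma~\ref{series}(i) and Lemma~\ref{refl}. As $\gamma<3$, we obtain
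\[
\|h_+\|_{0,q-1/3}\leq C\big\|h_-|_{y=0}\big\|_{*,q-1/3}\leq C\int_0^\infty\jp z^{-3}z_*^{-\gamma/3}\,dz\leq C .
\]
Now apply Lemma~\ref{prod}(iii) to $h_+=\phi h_+$. With $\Delta$ evaluated at $z=0$ for the sign $+$, the first term of \eqref{duh} contributes to the $\X_q$ norm at most
\[
C\sup_{n,y}\ \jp y^4|n|^{-1/3}P^{1/3}e^{-\Delta}=C\sup_{n,y}\ \jp y^{13/3}e^{-\Delta}.
\]
This is finite by \eqref{Delta}, since $\vartheta\geq\frac12$ when $z=0$ and $y\geq1$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{main}.}
Let $\eps\leq\varrho$, with $\varrho$ small, and consider
\begin{equation}\label{ball}
\cB_\varrho=\big\{(U,\kappa)\in\X_5\times\R:\ \|U\|_5+|\kappa-1|\leq\varrho\big\}.
\end{equation}
This set is complete for the distance $\|U-\widetilde U\|_4+|\kappa-\widetilde\kappa|$, because $\|\cdot\|_5$ is lower semicontinuous on $\X_4$.

\smallskip
\noindent\emph{The fixed point map.} Given $(U,\kappa)\in\cB_\varrho$, define $B$ and $S$ by \eqref{BS}. By Lemmas~\ref{alg} and~\ref{prod}, $\|B\|_5\leq C\varrho$ and $\|S\|_{y,5}\leq C\varrho\jp y^{-4}$. Written for the profile, \eqref{kin} is a linear first order equation with rapidly decreasing coefficients. We solve it along characteristics, first from $y=\infty$ to $y=0$ for $w<0$, and then from $y=0$ for $w>0$, with the data \eqref{BC}. Along a characteristic $|dw/dy|=|B|\leq C\varrho\jp y^{-4}$. The support in $w$ of the solution $g$ therefore stays within $C\varrho$ of that of $p$, and so inside $\{|w|\in I\}$. Differentiating the equation shows that $g$ is regular. By Proposition~\ref{transport}, $\tn g_5\leq C\varrho$.

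Since $g=L^{-1}S+L^{-1}\pa_w(Bg)$, we have $\cJ g=\sum_k\cK_k(\kappa aF^k)+\cN(B,g)$. Hence \eqref{A}--\eqref{K} say that $(U,\kappa)=(U^*,\kappa^*)$, where $\kappa^*$ is the right side of \eqref{K} and
\begin{equation}\label{map}
\begin{split}
U^*={}&\cD^{-1}\Big[(1-\chi)E^0-\sum_{k=1}^2\cK_k(\kappa aF^k)-\cK_3\big((\kappa a-1)U\big)-\cN(B,g)\Big]\\
&+\cG\Big[k_D^2\,\overline{(\kappa a-1)U}-\kappa\omega_p^2\,\overline{aF^1}-\int\overline{Bg}\,dw\Big].
\end{split}
\end{equation}
By Lemma~\ref{alg}, Proposition~\ref{linear} and Lemma~\ref{echo}, there is $C_0\geq1$ such that
\[
\|U^*\|_5+|\kappa^*-1|\leq C_0(\eps+\varrho^2).
\]

Take a second point $(\widetilde U,\widetilde\kappa)\in\cB_\varrho$, at distance $\ell$ from the first. Then $\|B-\widetilde B\|_4\leq C\ell$. The difference $g-\widetilde g$ solves \eqref{kin}, \eqref{BC} with coefficient $B$ and source
\[
S-\widetilde S+\widetilde g\,\pa_w(B-\widetilde B)+(B-\widetilde B)\,\pa_w\widetilde g .
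\]
By Lemma~\ref{prod} and the bound on $\tn{\widetilde g}_5$, the norm $\|\cdot\|_{y,4}$ of this source is at most $C\ell\jp y^{-3}$. So $\tn{g-\widetilde g}_4\leq C\ell$. Using bilinearity and Lemma~\ref{echo} with $q=4$, we see that the two images are at distance at most $C\varrho\ell$.

Thus there is $\varrho_0>0$ such that the map is a contraction of $\cB_\varrho$ into itself whenever $2C_0\eps\leq\varrho\leq\varrho_0$. For small $\eps$ it has a unique fixed point in $\cB_{\varrho_0}$, and this point satisfies
\begin{equation}\label{size}
\|U\|_5+\|B\|_5+\tn g_5\leq C\eps,\qquad|\kappa-1|\leq C\eps^2 .
\end{equation}
By Lemma~\ref{red}, formulas \eqref{coord} and \eqref{fg} define a smooth solution of \eqref{VP}, \eqref{wall}, \eqref{inf}.

\smallskip
\noindent\emph{Proof of (i) and (ii).} For $y\geq1$ we have $a=1$, $y=x-\xi(t)$, $u=v-\xi'(t)$ and $E-\xi''=U$. So (i) follows there from \eqref{decay} and \eqref{size}. Next, $G$ and its first derivatives in $(t,w)$ are bounded by $C\tn g_5$. Hence \eqref{kin} and \eqref{decay} give $|\pa_yG|\leq C\eps e^{-cy^s}$. This proves (ii) for $y\geq1$, with
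\[
f_\infty(t,v)=\kappa\mu(v)+v^{-3}G(t,\infty,1/v).
\]
For $y\leq1$ both estimates are immediate from \eqref{size}.

\smallskip
\noindent\emph{Positivity and proof of (iii).} Let $(U,\kappa)$ be any point of $\cB_{\varrho_0}$, and let $f$ be given by \eqref{fg} with the $g$ constructed above. If $|v|\leq v_0/2=2$, then $|u|<3$, and so $f=\kappa\mu(0)$. On a particle trajectory through a point with $|v|>2$, we have $|dw/dy|\leq C\varrho_0|w|\jp y^{-4}$ as long as $|w|\leq1$. For small $\varrho_0$, $|w|$ therefore stays between two positive constants less than $1$. Followed backward in time, the trajectory goes to $x=\infty$ with $v<0$, after at most one reflection. Since $f$ is constant along it, \eqref{inf} gives $f\geq0$.

The same argument shows that $f$ is the only smooth specular solution of the Vlasov equation in the field $E$ that satisfies \eqref{inf} and equals $\kappa\mu(0)$ for $|v|\leq2$. By Lemma~\ref{red}, every solution as in (iii) with $(U,\kappa)\in\cB_{\varrho_0}$ is then a fixed point of our map. This proves uniqueness.\qed

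\medskip
\noindent{\bf Proof of Corollary~\ref{cor}.}
Let $U^\lin=\cD^{-1}[(1-\chi)E^0-\cK_1F^1-\cK_2F^2]$. Since $F^1$ has mean zero, \eqref{map} and \eqref{size} give $\|U-U^\lin\|_5\leq C\eps^2$.

We extend $\cK_k$ and $\cD^{\pm1}$ to bounded modes by \eqref{Kk} and \eqref{Dinv}. The function $h=p_1L(\chi\xi)$ is odd in $w$ at $y=0$, and
\[
Lh=p_3\chi\xi''-p_2F^2-p_1F^1,\qquad \cJ h=\omega_p^2\chi\xi .
\]
Therefore
\[
\cK_3(\chi\xi'')-\cK_2F^2-\cK_1F^1=\omega_p^2\chi\xi .
\]
To justify this identity, first replace $\chi$ by $\chi e^{-\iota y}$ throughout, so that $h$ is regular and satisfies \eqref{BC}, and then let $\iota\downarrow0$ in \eqref{Kk}. By \eqref{xi}, it follows that $\cD(U^\lin+\chi\xi'')=E^0$. For $n\geq1$, formulas \eqref{Dinv}, \eqref{kn} and \eqref{landau} now give
\[
(U^\lin+\chi\xi'')_n(y)=E_n^0\Big(1+2\int_0^{ny}k_n(r)\,dr\Big)=E_n^\lin(y).
\]
Hence $|E(t,x)-E^\lin(t,y)|\leq C\eps^2e^{-cy^s}$ by \eqref{decay}. The last display and \eqref{adm} also show that $|\pa_yE^\lin|\leq C\eps e^{-cy^s}$. Since $|x-y|\leq C\eps$, the corollary follows.\qed

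\end{document}
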